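\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ri}{\mathcal{R}}
\newcommand{\ux}{\mathcal{X}}
\newcommand{\cl}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inc}{\mathrm{inc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Vor}{Vor}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{Almost Linear-Size Approximate Rips Filtrations\\ in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Rips filtration of $n$ points has exponentially many simplices, and sparse
approximations of it lose either their size or their quality as the dimension of
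the data grows. We determine the trade-off between the two for Euclidean point
sets of arbitrary dimension: for every sufficiently large constant $c$, the
optimal size of a $c$-approximation is $n^{1+\Theta(1/c^4)}$. The upper bound
covers all homological degrees at once, does not depend on the dimension or the
spread, and is attained by a randomized polynomial-time algorithm. For
$c=\Theta(\log^{1/4}n)$ the size is $O(n\log\log n)$. For subsets of $\ell_p$ with
$1\le p\le 2$, the optimal size is $n^{1+\Theta(1/c^{2p})}$. The construction
overlays many coarse Gaussian--Voronoi tessellations.
\end{abstract}

\section{Introduction}
\label{section:intro}

\emph{Persistent homology}~\cite{eh-book,elz} summarizes a data set by recording
at which scales its components, loops and higher-dimensional holes appear and
vanish. This record is the \emph{barcode}.

For a point cloud, the usual input to the computation is the
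\emph{(Vietoris-)Rips filtration}, whose complex at scale $\alpha$ has one simplex
for each subset of diameter at most $\alpha$. On $n$ points it ends with $2^n-1$
simplices, and even its $k$-skeleton has $\Theta(n^{k+1})$. One therefore looks
for a \emph{$c$-approximation}: a smaller object whose barcode is correct up to a
factor $c$ in the scale. How small can such an object be?

In low dimensions, linear size suffices. Sheehy~\cite{sheehy} gave a
$(1+\eps)$-approximation of the $k$-skeleton with $n(1/\eps)^{O(\lambda k)}$
simplices, where $\lambda$ is the doubling dimension;
see~\cite{bs,cjs,ckr-digital,dfw,ks} for related schemes and~\cite{ekk} for a
direct linear bound on persistent Betti numbers. All these bounds are at least
exponential in the dimension. For high-dimensional data, Choudhary, Kerber and
Raghvendra traded quality for size. In $\R^d$ they obtained the factor
$O(d)$~\cite{ckr-polynomial} and then $O(d^{1/4})$~\cite{ckr-lattices}, with
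$n2^{O(d\log k)}$ simplices, and later reduced the size to $n2^{O(d)}$ by using
cubical cells~\cite{ckr-cubical}. After a Johnson--Lindenstrauss
projection~\cite{jl}, the last result gives the factor $O(\log^{1/4}n)$ with size
$n^{O(1)}$. On the negative side, a superpolynomial lower bound is known for
Euclidean \v{C}ech filtrations when the factor tends to $1$~\cite{ckr-polynomial}.
McCabe~\cite{mccabe} recently showed that general metric spaces need superlinear
size for every constant factor, using graphs of high girth.

\subparagraph*{Contributions}
We show that for Euclidean point sets of unrestricted dimension and every
sufficiently large constant $c$, the optimal size of a $c$-approximation of the
Rips filtration is
\[
n^{1+\Theta(1/c^4)}.
\]
The upper bound (Theorem~\ref{theorem:main}) is $O(n^{1+O(1/c^4)}\log c)$ with
absolute constants. It counts the cells of all dimensions over all scales. Thus,
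for every $\eps>0$, there is a constant-factor approximation of the \emph{entire}
barcode of size $O(n^{1+\eps})$. At the factor $O(\log^{1/4}n)$
of~\cite{ckr-cubical,ckr-lattices}, the size drops from polynomial to
$O(n\log\log n)$. The approximation can be computed in randomized polynomial time.

The lower bound (Theorem~\ref{theorem:lower}) counts bars, so it holds however the
approximation is represented. In particular, Euclidean data admit no
constant-factor approximation of linear size. Both bounds extend to $\ell_p$ for
$1\le p\le2$, with the exponent $1+\Theta(1/c^{2p})$
(Corollary~\ref{corollary:lp}).

As in~\cite{ckr-lattices}, we discretize space and keep the part of the
discretization near the data. We replace the grid by an overlay of about
$(\log n)/c^4$ random Voronoi diagrams per scale. The cells of our complexes are
products of simplices, one factor for each diagram. A simplicial filtration with
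the same barcode and the same size bound can be derived from them.

Three ingredients make the bounds work:
\begin{itemize}
\item Each diagram is coarser than the current scale by a constant factor, so it
adds only a constant factor to the size. Its ability to separate two points grows
with the \emph{square} of their distance. This is the effect behind Euclidean
locality-sensitive hashing~\cite{ai} and the spanners of Har-Peled, Indyk and
Sidiropoulos~\cite{his}, which have about $n^{1+O(1/t^2)}$ edges at stretch $t$.
Our exponent is the same, with $t=c^2$. The diagrams are the Gaussian--Voronoi
tessellations of Gusakova, Kabluchko and Th\"ale~\cite{gkt}.

\item A spanner only has to control pairs of points, whereas we must count the
faces of all codimensions that meet the convex hull of a cluster. We attach to each
face a single linear inequality that holds on it. If the face meets the hull, the
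inequality holds at an input point. As a result, the count grows only like the
\emph{square root} of the number of points in the cluster
(Lemma~\ref{lemma:count}).

\item A greedy cover, in the spirit of sparse covers~\cite{ap}, groups the simplices
of a Rips complex into clusters of comparable diameter such that the square roots
of their sizes sum to at most $n$ (Lemma~\ref{lemma:cover}).
\end{itemize}
We prove the approximation guarantee with acyclic carriers and scale balancing,
both of which were brought to this problem in~\cite{ckr-lattices}. Our constants
are large, and we make no attempt to optimize them.

\subparagraph*{Outline}
Section~\ref{section:background} fixes the topological notions.
Section~\ref{section:diagrams} studies overlays of Gaussian diagrams, and
Section~\ref{section:scheme} builds the approximation from them. Its size and its
computation are the subject of Section~\ref{section:size}. The lower bound is in
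Section~\ref{section:lower}, and Section~\ref{section:conclusion} lists open
problems.

\section{Background}
\label{section:background}

We refer to~\cite{ccggo,eh-book,munkres} for details. Throughout, $P$ is a set of
$n\ge2$ points, $|\cdot|$ is the Euclidean norm, and $B(x,\rho)$ is a closed ball.

\subparagraph*{Complexes}
The Rips complex $\ri_\alpha$ consists of the non-empty subsets of $P$ of diameter
at most $\alpha$. Besides simplicial complexes, we use subcomplexes of products of
simplicial complexes. A \emph{cell} of such a product is a tuple
$\tau=(\tau_1,\dots,\tau_m)$ of simplices. Its dimension is $\sum_b(|\tau_b|-1)$,
and its \emph{faces} arise by replacing the $\tau_b$ with non-empty subsets. The
chain complex of a product is the tensor product of the chain complexes of the
factors. Forgetting some of the factors defines a \emph{projection}. On chains, a
projection sends a cell to its image if the two have the same dimension, and to
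zero otherwise.

\subparagraph*{Homology and carriers}
We write $H_j$ for reduced homology over a fixed field $\F$, and $H$ for the sum
over all $j$. A non-empty complex is \emph{acyclic} if its reduced homology
vanishes. An \emph{acyclic carrier} $\Phi$ from $K$ to $L$ assigns an acyclic
subcomplex $\Phi(\tau)\subseteq L$ to each cell $\tau$ of $K$, such that
$\Phi(\tau')\subseteq\Phi(\tau)$ whenever $\tau'$ is a face of $\tau$. It
\emph{carries} a chain map if the image of every $\tau$ is a chain in $\Phi(\tau)$.
All our chain maps preserve the augmentation.

\begin{theorem}[{Acyclic carrier theorem~\cite[\S13]{munkres}}]
\label{theorem:carrier}
Every acyclic carrier carries a chain map, and any two chain maps that it carries
induce the same map on homology.
\end{theorem}

We also use the nerve theorem~\cite{bkrr} in two forms. A finite union of compact
convex sets is homotopy equivalent to their nerve. The same holds for a finite union
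of subcomplexes all of whose non-empty intersections are contractible.

\subparagraph*{Towers}
A \emph{tower} is a sequence $(K_i)_{i\in\Z}$ of finite complexes, connected by
simplicial maps or by projections, that is constant for small $i$ and for large
$i$. A filtration is the case where the maps are inclusions. A cell of $K_i$ is
\emph{included} at step $i$ if it is not the image of a cell of $K_{i-1}$. The cells
of the initial complex count as included once. As
in~\cite{ckr-cubical,ckr-lattices}, the \emph{size} of a tower is the total number
of included cells.

\subparagraph*{Barcodes and interleavings}
A \emph{persistence module} is a family $(V_\alpha)_{\alpha>0}$ of vector spaces
with compatible maps $V_\alpha\to V_{\alpha'}$ for $\alpha\le\alpha'$. The homology
of a tower becomes such a module once its steps are labeled with scales, and it
decomposes into intervals, the \emph{bars}. Two modules are
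\emph{$c$-interleaved} if there are maps $V_\alpha\to W_{c\alpha}$ and
$W_\alpha\to V_{c\alpha}$ that commute with the structure maps and whose two
compositions are the structure maps from $\alpha$ to $c^2\alpha$. This is the strong
interleaving of~\cite{ccggo}. It implies that the barcodes have bottleneck distance
at most $\ln c$ on the logarithmic scale. A \emph{$c$-approximation} of the Rips
filtration is a tower whose homology is $c$-interleaved with
$(H_j(\ri_\alpha))_{\alpha>0}$ in every degree $j$.

\begin{lemma}
\label{lemma:bars}
A tower has at most as many bars in degree $j$ as it has included $j$-cells.
\end{lemma}

\begin{proof}
A $j$-cell that is not included is the image of a $j$-cell. Hence, starting from a
step at which the tower is still constant, the $j$-chains form a graded
$\F[x]$-module generated by the $g$ included $j$-cells. Since $\F[x]$ is a principal
ideal domain, the submodule of cycles and its quotient $H_j$ are generated by $g$
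elements as well. The number of bars is the dimension of $H_j/xH_j$~\cite{zc}, which
is at most $g$.
\end{proof}

\section{Gaussian diagrams and overlays}
\label{section:diagrams}

Fix a \emph{width} $w>0$. A \emph{site} is a pair $u=(z,t)\in\R^d\times(0,\infty)$,
and its \emph{power} at $x\in\R^d$ is
\[
f_u(x):=\ln t+\frac{|x-z|^2}{2w^2}.
\]
A \emph{Gaussian diagram} of width $w$ is a Poisson process of sites with intensity
$(2\pi w^2)^{-d/2}\,dz\,dt$. A site \emph{wins} at $x$ if no site has smaller power
at $x$. Up to normalization, the sets on which the sites win form the
Gaussian--Voronoi tessellation of~\cite{gkt}. We only need the following
description, in which the dimension plays no role.

\begin{lemma}
\label{lemma:local}
Fix $r\in\R^d$ and enumerate the sites $u_1,u_2,\dots$ by increasing power at $r$.
Then
\[
f_{u_j}(x)=\ln\Gamma_j-\frac{\langle g_j,x-r\rangle}{w}+\frac{|x-r|^2}{2w^2},
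\]
where $\Gamma_1<\Gamma_2<\cdots$ is a Poisson process of rate $1$ on $(0,\infty)$,
and the $g_j$ are standard Gaussian vectors, independent of each other and of the
$\Gamma_j$.
\end{lemma}

\begin{proof}
Substitute $g=(z-r)/w$ and $\Gamma=te^{|g|^2/2}$. This turns the intensity into the
product of Lebesgue measure and the standard Gaussian measure, so the mapping and
marking theorems~\cite{kingman} give the joint law. The formula follows by expanding
$|x-z|^2$.
\end{proof}

The expected number of sites with power at most $T$ somewhere in $B(r,\rho)$ is at
most $e^T\,\E e^{|g|\rho/w}<\infty$. Almost surely, therefore, every point has a
winner, and only finitely many sites win on any bounded set.

\subparagraph*{Overlays}
Consider $m\ge0$ independent Gaussian diagrams, possibly of different widths. A
\emph{cell} of their \emph{overlay} is a tuple $\tau=(\tau_1,\dots,\tau_m)$, where
$\tau_b$ is a finite non-empty set of sites of the $b$-th diagram. Its
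\emph{region} is
\[
\Vor(\tau):=\{x\in\R^d\mid\text{for every $b$, all sites of $\tau_b$ win at $x$}\}.
\]
The difference of two powers in the same diagram is affine, so regions are closed
and convex. A face of $\tau$ has a region containing $\Vor(\tau)$. Thus, for a bounded
set $U$,
\[
X(U):=\{\tau\mid\Vor(\tau)\cap U\neq\emptyset\}
\]
is a finite complex of products of simplices. For $m=0$ there is a single cell, a
vertex with region $\R^d$.

\begin{lemma}
\label{lemma:acyclic}
If $K$ is non-empty, compact and convex, then $X(K)$ is acyclic.
\end{lemma}

\begin{proof}
The compact convex sets $\Vor(v)\cap K$, for the vertices $v$ of $X(K)$, cover $K$.
Their nerve $N$ is therefore contractible. For $x\in K$, let $\tau(x)$ be the cell
formed by all winners at $x$. The complex $X(K)$ is the union of the finitely many
cells $\tau(x)$, and $N$ is the union of the simplices spanned by their vertex sets.
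Any collection of these cells intersects in a cell if their vertex sets have a common
element, and is disjoint otherwise. The same is true of the simplices. So the two
covers have the same nerve, and $X(K)$ is homotopy equivalent to $N$.
\end{proof}

From now on, $s\ge2$ is a real parameter and
\[
M:=\lceil(\ln n)/s^2\rceil.
\]
The next lemma shows that $M$ diagrams cut the neighborhood of $P$ into pieces of
diameter $O(sw)$.

\begin{lemma}
\label{lemma:diameter}
Let $U$ be a union of convex hulls of subsets of $P$, each of diameter at most $w$.
Overlay $M$ diagrams of width $w$. With probability at least $1-1/(8n^2)$, every
vertex $v$ satisfies $\diam(\Vor(v)\cap U)\le15sw$.
\end{lemma}

\begin{proof}
For a vertex $v=(u_1,\dots,u_M)$ put $f_v:=\sum_bf_{u_b}$, and let $f:=\min_vf_v$. On
$\Vor(v)$ we have $f=f_v$. Each function $f_v(x)-M|x|^2/(2w^2)$ is affine, so
$f(x)-M|x|^2/(2w^2)$ is concave. Let $t>0$.

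We first bound $f$ from above. For $p\in P$, let $v(p)$ be the vertex of winners at
$p$. If $q\in P$ and $|p-q|\le w$, then Lemma~\ref{lemma:local} with $r=p$ gives
\[
\E\,e^{f_{v(p)}(q)}=\big(\E\Gamma_1\cdot e^{|p-q|^2/w^2}\big)^M\le e^M .
\]
By Markov's inequality, $f_{v(p)}(q)\le M+t$ for all such pairs, except with
probability $n^2e^{-t}$. If $Q$ is one of the subsets defining $U$ and $p\in Q$, then
convexity gives $f\le f_{v(p)}\le\max_{q\in Q}f_{v(p)}(q)$ on $\conv Q$. Hence
\begin{equation}
\label{equation:upper}
\Pr\big[f(x)>M+t\text{ for some }x\in U\big]\le n^2e^{-t}.
\end{equation}

Next we bound $f$ from below. At a fixed point $r$ we have
$\E\,e^{-f(r)/2}=(\E\Gamma_1^{-1/2})^M=\pi^{M/2}\le e^M$. So, except with probability
$n^2e^{-t}$, we have $f\ge-2M-2t$ at all midpoints $(q+q')/2$ with $q,q'\in P$. For
$x,x'\in U$, the point $y=(x+x')/2$ is a convex combination $\sum_l\theta_lr_l$ of such
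midpoints with $|r_l-y|\le w$. Concavity yields
\[
f(y)\ge\sum_l\theta_lf(r_l)-\frac{M}{2w^2}\sum_l\theta_l|r_l-y|^2\ge-3M-2t .
\]

Take $t=8\ln n\le8s^2M$. Both bounds hold except with probability
$2n^{-6}\le1/(8n^2)$. If $x,x'\in\Vor(v)\cap U$, then $y\in\Vor(v)$ too, and $f$ agrees
with the quadratic $f_v$ at all three points. Therefore
\[
\frac{M|x-x'|^2}{8w^2}=\frac{f(x)+f(x')}2-f(y)\le4M+3t\le28s^2M,
\]
and $|x-x'|^2\le224s^2w^2\le(15sw)^2$.
\end{proof}

\subparagraph*{Counting cells}
The following estimate is the core of the size bound. It involves neither $d$ nor a
bound on the dimension of the cells. The subset $Z$ will serve to remove the
dependence on the spread; on a first reading one may take $Z=Q$.

\begin{lemma}
\label{lemma:count}
Let $Z\subseteq Q\subseteq P\cap B(r,\rho)$ be non-empty, with every point of $Q$
within distance $\rho/s$ of $Z$. Overlay independent diagrams of widths
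$w_1,\dots,w_m\ge2^{15}\rho$. Then
\[
\E\sum_{\tau\in X(\conv Q)}2^{\dim\tau}\ \le\ |Z|^{1/2}\;n^{1/(2s^2)}\,
\exp\Big(2^{16}\sum_{b=1}^m\frac{\rho}{w_b}\Big).
\]
\end{lemma}

\begin{proof}
Enumerate the sites of each diagram as in Lemma~\ref{lemma:local}, with respect to
$r$. A cell is then a tuple $(S_1,\dots,S_m)$ of finite non-empty sets of positive
integers.

\textbf{First step: a linear inequality.} For one such set $S$, define
\[
m_i:=|\{j\in S\mid j>i\}|,\qquad a_i:=\min(i,m_i)\quad(i\ge0),\qquad
\lambda_j:=a_{j-1}-a_j\quad(j\ge1).
\]
Since $a_0=0$ and $a_i=0$ for large $i$, we have $\sum_j\lambda_j=0$. Each $\lambda_j$
lies in $\{-1,0,1\}$. If $j\notin S$, then $m_j=m_{j-1}$, and so $\lambda_j\le0$. It
follows that $\|\lambda\|^2:=\sum_j\lambda_j^2\le2|S|$. For $S=\{1\}$ we have
$\lambda=0$.

Suppose that all sites of $S$ win at $x$. Then $\sum_j\lambda_jf_{u_j}(x)\le0$, because
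the coefficients sum to zero and are positive only at sites of minimal power. By
Lemma~\ref{lemma:local}, this says
\begin{equation}
\label{equation:linear}
\Delta(S):=\sum_j\lambda_j\ln\Gamma_j\ \le\
\frac1w\Big\langle\sum_j\lambda_jg_j,\ x-r\Big\rangle .
\end{equation}

\textbf{Second step: the probability of one cell.} Fix $\tau=(S_1,\dots,S_m)$, and mark
the quantities of the $b$-th diagram with a superscript $b$. Put
\[
\kappa_b:=\frac{w_b}{2\rho},\qquad
\xi:=\frac1{2\rho}\sum_{b,j}\lambda^b_jg^b_j,\qquad
Y:=\max_{q\in Q}\langle\xi,q-r\rangle .
\]
Suppose that $\Vor(\tau)$ meets $\conv Q$ in a point $x$.
Multiplying~\eqref{equation:linear} by $\kappa_b$ and summing over $b$ gives
$\sum_b\kappa_b\Delta^b(S_b)\le\langle\xi,x-r\rangle\le Y$. As $\xi$ is independent of
the $\Gamma^b_j$,
\[
\Pr[\tau\in X(\conv Q)]\ \le\ \E\,e^Y\cdot\prod_b\E\,e^{-\kappa_b\Delta^b(S_b)} .
\]
The vector $\xi$ is Gaussian with covariance $\beta I$, where
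$\beta=\sum_b\|\lambda^b\|^2/(4\rho^2)$. Let $z(q)\in Z$ be a point nearest to $q$. Then
$Y\le Y_1+Y_2$ for $Y_1:=\max_{z\in Z}\langle\xi,z-r\rangle$ and
$Y_2:=\max_{q\in Q}\langle\xi,q-z(q)\rangle$. Bounding maxima by sums, and using
Jensen's inequality for $Y_2$, we get
\[
\E\,e^{2Y_1}\le|Z|\,e^{2\beta\rho^2},\qquad
\E\,e^{2Y_2}\le\big(\E\,e^{2s^2Y_2}\big)^{1/s^2}
\le\big(n\,e^{2s^2\beta\rho^2}\big)^{1/s^2}=n^{1/s^2}e^{2\beta\rho^2}.
\]
By Cauchy--Schwarz,
$\E\,e^Y\le|Z|^{1/2}n^{1/(2s^2)}\prod_be^{\|\lambda^b\|^2/2}$. The sum over all cells now
factors, and the expectation in the lemma is at most
\[
|Z|^{1/2}\,n^{1/(2s^2)}\prod_bW(\kappa_b),\qquad\text{where}\quad
W(\kappa):=\sum_S2^{|S|-1}\,e^{\|\lambda\|^2/2}\;\E\,e^{-\kappa\Delta(S)} .
\]
It remains to show that $W(\kappa)\le1+2^{15}/\kappa$ for $\kappa\ge2^{14}$.

\textbf{Third step: one diagram.} Summation by parts gives
$\Delta(S)=\sum_{i\ge1}a_i\ln(\Gamma_{i+1}/\Gamma_i)$. The ratios
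$\Gamma_i/\Gamma_{i+1}$ of a Poisson process are independent with distribution
$\mathrm{Beta}(i,1)$. Equivalently, the variables $i\ln(\Gamma_{i+1}/\Gamma_i)$ are
independent and exponential with mean $1$. Hence
\[
\E\,e^{-\kappa\Delta(S)}=\prod_{i\ge1}\Big(1+\kappa\,\frac{a_i}i\Big)^{-1}.
\]
The set $S=\{1\}$ contributes $1$ to $W(\kappa)$. Let $S\ne\{1\}$ and $h:=|S|$. We use
two disjoint ranges of $i$.

For $i\le\lceil h/2\rceil$ we have $a_i\ge i/2$. Indeed, $m_1=1$ if $h=1$, and for
$h\ge2$ we have $i\le2h/3$ and so $m_i\ge h-i\ge i/2$. These indices contribute a
factor of at most $(2/\kappa)^{\lceil h/2\rceil}$.

For $i>h$ we have $a_i=m_i<i$. Since $1+\kappa y\ge e^{2y}$ for $y\in[0,1]$, these
indices contribute a factor of at most
\[
\prod_{i>h}e^{-2m_i/i}=\prod_{j\in S}\exp\Big(-2\sum_{h<i<j}\frac1i\Big)
\le\prod_{j\in S}\min\Big(1,\frac{h+1}j\Big)^2 .
\]
We have $\sum_{j\ge1}\min(1,(h+1)/j)^2\le2(h+1)\le4h$. So the sum of the last product
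over all sets $S$ of size $h$ is at most $(4h)^h/h!\le(4e)^h$. Finally,
$2^{h-1}e^{\|\lambda\|^2/2}\le(2e)^h$ and $8e^2\le60$. For $\kappa\ge2^{14}$ we conclude
that
\[
W(\kappa)-1\le\sum_{h\ge1}60^h\Big(\frac2\kappa\Big)^{\lceil h/2\rceil}
\le2\sum_{l\ge1}\Big(\frac{7200}\kappa\Big)^l\le\frac{28800}\kappa\le\frac{2^{15}}\kappa .
\qedhere
\]
\end{proof}

\section{Approximation scheme}
\label{section:scheme}

Let $P\subset\R^d$. For $i\in\Z$ we set
\[
\alpha_i:=2^i,\qquad\rho_i:=5\alpha_i,\qquad w_i:=2^{15}\rho_i,\qquad D_i:=15sw_i .
\]
We first group the simplices of the Rips filtration into clusters, and then
discretize the convex hulls of the clusters.

\subparagraph*{Clusters}
The following cover matches the square root in Lemma~\ref{lemma:count}.

\begin{lemma}
\label{lemma:cover}
Every graph with $N$ vertices has a family of vertex sets $Z$ such that
\begin{itemize}
\item each $Z$ lies within graph distance $2$ of one of its vertices,
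\item each clique is contained in some $Z$, and
\item $\sum_Z|Z|^{1/2}\le N$.
\end{itemize}
\end{lemma}

\begin{proof}
While vertices remain, choose a vertex $r$ whose closed neighborhood in the remaining
graph is largest, say of size $\delta$. Output the set $Z$ of vertices within distance
$2$ of $r$ in the remaining graph, and delete the closed neighborhood of $r$. By the
choice of $r$ we have $|Z|\le\delta^2$, and the numbers $\delta$ sum to $N$. Given a
clique, consider the first round that deletes one of its vertices. All its vertices
are still present in that round and lie within distance $2$ of $r$.
\end{proof}

Say that a subset of $P$ is \emph{born at scale $i$} if its diameter lies in
$(\alpha_{i-1},\alpha_i]$, and let $P_i$ be the union of these subsets. Put
$\eps:=2^{-L}$ with $L:=\lceil\log_2s\rceil+1$, so that $\eps\le1/(2s)\le1/4$. Call a set
\emph{$\delta$-separated} if its pairwise distances exceed $\delta$. Choose a maximal
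$\eps\alpha_i$-separated subset $N_i\subseteq P_i$, and let $\nu:P_i\to N_i$ map each point
to a nearest point of $N_i$. Then $|p-\nu(p)|\le\eps\alpha_i$.

Join two points of $N_i$ if their distance is at most $2\alpha_i$, and apply
Lemma~\ref{lemma:cover} to this graph. For each set $Z$ obtained, $Q:=\nu^{-1}(Z)$ is a
\emph{cluster} at scale $i$ with \emph{core} $Z$. It lies in a ball of radius $\rho_i$, and
each of its points is within distance $\rho_i/s$ of $Z$. If $\sigma$ is born at scale $i$,
then $\nu(\sigma)$ is a clique, so $\sigma$ is contained in a cluster at scale $i$.

Let $\cl_i$ consist of the singletons of $P$ and of all clusters at scales at most $i$, and
put
\[
U_i:=\bigcup_{Q\in\cl_i}\conv Q .
\]
The sets $U_i$ increase with $i$. Every simplex of $\ri_{\alpha_i}$ is contained in a member
of $\cl_i$, and every member of $\cl_i$ has diameter at most $10\alpha_i$.

\subparagraph*{Approximation complex}
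Call a scale $i$ \emph{relevant} if two points of $P$ have distance in $[D_i/2,3D_i]$. Each
pair makes at most three scales relevant, so there are at most $2n^2$ of them. For every
relevant scale $i$ we draw $M$ Gaussian diagrams of width $w_i$, all independently.

Write $X_i(\cdot)$ for the complexes defined by the overlay of the diagrams of \emph{all}
scales $j\ge i$. Our approximation complex at scale $i$ is
\[
\ux_i:=X_i(U_i).
\]
Let $\pi$ be the projection that forgets the diagrams of scale $i$, if there are any. Since
$\Vor(\tau)\subseteq\Vor(\pi\tau)$ and $U_i\subseteq U_{i+1}$, it maps $\ux_i$ to $\ux_{i+1}$.
For small $i$ we have $U_i=P$, and almost surely $\ux_i$ consists of at most $n$ vertices. For
large $i$ it is a single vertex. So $(\ux_i)_{i\in\Z}$ is a tower.

\begin{lemma}
\label{lemma:good}
With probability at least $3/4$, we have $\diam(\Vor(v)\cap U_i)\le D_i$ for all $i$ and all
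vertices $v$ of $\ux_i$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma:diameter} to $U_i$ and the diagrams of scale $i$. By a union bound, the
claim holds at all relevant scales with probability at least $3/4$. It also holds whenever
$D_i\ge\diam P$. We treat the other scales by downward induction.

Let $i$ be a scale that is not relevant, and let $x,x'\in\Vor(v)\cap U_i$. The claim for $i+1$
gives $|x-x'|\le2D_i$. Each of $x,x'$ is within distance $10\alpha_i\le D_i/4$ of $P$. If
$|x-x'|>D_i$, then two points of $P$ have distance in $[D_i/2,3D_i]$, a contradiction.
\end{proof}

\subsection{Interleaving}

Assume that the conclusion of Lemma~\ref{lemma:good} holds. Let $\ell$ be the least integer
with $2^\ell\ge5D_0$, so that $\alpha_{i+\ell}\ge5D_i$ for all $i$.

For each cell $\tau\in\ux_i$, choose $Q_\tau\in\cl_i$ and a point
$x_\tau\in\Vor(\tau)\cap\conv Q_\tau$. Let $A_i(\tau)\subseteq P$ be the union of the sets
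$Q_{\tau'}$ over all faces $\tau'$ of $\tau$, including $\tau$ itself. Then
\begin{equation}
\label{equation:near}
A_i(\tau)\subseteq B(y,2D_i)\qquad\text{for every }y\in\Vor(\tau)\cap U_i .
\end{equation}
Indeed, if $v$ is a vertex of a face $\tau'$, then $y$ and $x_{\tau'}$ both lie in
$\Vor(v)\cap U_i$. Hence $|y-x_{\tau'}|\le D_i$, while $\diam Q_{\tau'}\le10\alpha_i\le D_i$.

We identify a set of points with the full simplex on it, and define two acyclic carriers.
\begin{itemize}
\item From $\ri_{\alpha_i}$ to $\ux_i$, we send $\sigma$ to $X_i(\conv\sigma)$. This is a
subcomplex of $\ux_i$ because $\conv\sigma\subseteq U_i$, and it is acyclic by
Lemma~\ref{lemma:acyclic}.
\item From $\ux_i$ to $\ri_{\alpha_{i+\ell}}$, we send $\tau$ to $A_i(\tau)$. This set has diameter
at most $4D_i$ by~\eqref{equation:near}, so it is a simplex.
\end{itemize}
Both assignments respect faces. Let $\phi_i$ and $\psi_i$ be chain maps carried by the first and
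the second, respectively.

\begin{lemma}
\label{lemma:commute}
On homology, the following identities hold for all $i$, where $\inc$ denotes inclusions of Rips
complexes:
\[
\text{\rm(a)}\ \ \psi_i\,\phi_i=\inc,\qquad
\text{\rm(b)}\ \ \phi_{i+\ell}\,\psi_i=\pi^\ell,\qquad
\text{\rm(c)}\ \ \pi\,\phi_i=\phi_{i+1}\,\inc,\qquad
\text{\rm(d)}\ \ \inc\,\psi_i=\psi_{i+1}\,\pi .
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{theorem:carrier}, it suffices to find an acyclic carrier for both sides of each
identity. All assignments below clearly respect faces.
\begin{itemize}
\item[(a)] Send $\sigma\in\ri_{\alpha_i}$ to the union of $\sigma$ and all $A_i(\tau)$ with
$\tau\in X_i(\conv\sigma)$. By~\eqref{equation:near}, this set lies within distance $2D_i$ of
$\conv\sigma$. Its diameter is at most $\alpha_i+4D_i\le5D_i$, so it is a simplex of
$\ri_{\alpha_{i+\ell}}$. It contains $\sigma$ and supports $\psi_i\phi_i(\sigma)$.

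\item[(b)] Send $\tau\in\ux_i$ to $X_{i+\ell}(\conv A_i(\tau))$. This is an acyclic subcomplex of
$\ux_{i+\ell}$, since $A_i(\tau)\in\ri_{\alpha_{i+\ell}}$. It supports
$\phi_{i+\ell}\psi_i(\tau)$, because $\psi_i(\tau)$ is a chain of subsets of $A_i(\tau)$. It contains
$\pi^\ell\tau$, because $x_\tau$ lies in both $\Vor(\pi^\ell\tau)$ and $\conv A_i(\tau)$.

\item[(c)] Send $\sigma\in\ri_{\alpha_i}$ to $X_{i+1}(\conv\sigma)$, which contains the projection of
$X_i(\conv\sigma)$.

\item[(d)] Send $\tau\in\ux_i$ to $A_i(\tau)\cup A_{i+1}(\pi\tau)$. Since
$x_\tau\in\Vor(\pi\tau)\cap U_{i+1}$, both sets lie in $B(x_\tau,2D_{i+1})$
by~\eqref{equation:near}. So their union is a simplex of $\ri_{\alpha_{i+1+\ell}}$.\qedhere
\end{itemize}
\end{proof}

\subsection{Scale balancing}

The maps $\phi_i$ keep the scale, while the maps $\psi_i$ increase it by a factor $O(s)$.
Following~\cite{ckr-lattices}, we relabel the tower so that the two directions share this loss.

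\begin{theorem}
\label{theorem:ratio}
With probability at least $3/4$, the tower $(\ux_i)$, with suitably labeled scales, is a
$2^{13}\sqrt s$-approximation of the Rips filtration of $P$.
\end{theorem}

\begin{proof}
For $\alpha_{i-1}\le\alpha<\alpha_i$, put $V_\alpha:=H(\ux_i)$ and consider
\[
H(\ri_\alpha)\xrightarrow{\ \inc\ }H(\ri_{\alpha_i})\xrightarrow{\ \phi_i\ }V_\alpha,
\qquad
V_\alpha\xrightarrow{\ \psi_i\ }H(\ri_{\alpha_{i+\ell}})\xrightarrow{\ \inc\ }H(\ri_{2^{\ell+1}\alpha}).
\]
By (c) and (d) of Lemma~\ref{lemma:commute}, these maps commute with the structure maps. By (a), (b)
and (c), their two compositions are the structure maps from $\alpha$ to $2^{\ell+1}\alpha$. Hence, for
$c:=2^{(\ell+1)/2}$, the module $(V_{\alpha/c})_{\alpha>0}$ is $c$-interleaved with
$(H(\ri_\alpha))_{\alpha>0}$. All maps preserve degrees. Finally,
$c^2<20D_0=1500\cdot2^{15}s<2^{26}s$.
\end{proof}

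\section{Size and computation}
\label{section:size}

\subsection{Size of the tower}

The number of scales that have clusters is not bounded independently of $n$. We first show that a
point belongs to few of the sets $N_i$ on average.

\begin{lemma}
\label{lemma:nets}
$\sum_{i\in\Z}|N_i|\le2(L+2)n=O(n\log s)$.
\end{lemma}

\begin{proof}
Let $\mu(\delta)$ be the largest size of a $\delta$-separated subset of $P$. We claim that
\[
|N_i|\le2\big(\mu(\eps\alpha_i)-\mu(4\alpha_i)\big).
\]
Since $\eps\alpha_i=\alpha_{i-L}$, $4\alpha_i=\alpha_{i+2}$ and $1\le\mu\le n$, the lemma then follows by
telescoping.

A point $z\in N_i$ belongs to a set born at scale $i$. That set contains two points at distance more
than $\alpha_i/2$. One of them, say $q$, satisfies $\alpha_i/4<|z-q|\le\alpha_i$. Thus $\nu(q)$ is a
second point of $N_i$, within distance $(1+\eps)\alpha_i$ of $z$.

Let $S$ be a $4\alpha_i$-separated subset of $P$ of size $\mu(4\alpha_i)$, and let $S_0$ consist of its
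points within distance $\eps\alpha_i$ of $N_i$. The balls $B(p,2\alpha_i)$ with $p\in S_0$ are disjoint,
and each contains two points of $N_i$. So $|S_0|\le|N_i|/2$. The disjoint union
$(S\setminus S_0)\cup N_i$ is $\eps\alpha_i$-separated and has at least $\mu(4\alpha_i)+|N_i|/2$ points,
which proves the claim.
\end{proof}

Define the \emph{weight} of the tower as the sum of $2^{\dim\tau}$ over all included cells. It is an
upper bound on the size.

\begin{theorem}
\label{theorem:size}
The expected weight of the tower $(\ux_i)$ is $O(n^{1+5/s^2}\log s)$.
\end{theorem}

\begin{proof}
Suppose that the region of $\tau\in\ux_i$ meets $U_{i-1}$ in a point $x$. Adding to $\tau$ one winner at
$x$ from each diagram of scale $i-1$ gives a cell of $\ux_{i-1}$ that projects to $\tau$. Consequently,
every cell included at scale $i$ belongs to $X_i(\conv Q)$ for some cluster $Q$ at scale $i$.

We apply Lemma~\ref{lemma:count} to such a cluster and its core $Z$, with $\rho=\rho_i$. The overlay has
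at most $M$ diagrams of width $w_j$ for each $j\ge i$, and
\[
2^{16}\sum_{j\ge i}M\,\frac{\rho_i}{w_j}=2M\sum_{j\ge i}2^{i-j}=4M .
\]
So $X_i(\conv Q)$ contributes at most $|Z|^{1/2}n^{1/(2s^2)}e^{4M}$ in expectation. By
Lemma~\ref{lemma:cover}, the numbers $|Z|^{1/2}$ at scale $i$ sum to at most $|N_i|$. Including the
initial vertices, the expected weight is at most
\begin{equation}
\label{equation:total}
n+n^{1/(2s^2)}\,e^{4M}\sum_i|N_i| .
\end{equation}
Now use $e^{4M}\le e^4n^{4/s^2}$ and Lemma~\ref{lemma:nets}.
\end{proof}

\subsection{Computing the tower}

We work with exact real arithmetic and exact sampling from standard distributions, and we treat the
solution of a linear program of polynomial size as a primitive. We may assume $s\le n$, since replacing a
larger $s$ by $n$ only improves the bounds. The output is the list of included cells with their scales.
This determines the tower, because $\pi$ only forgets factors.

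\subparagraph*{Algorithm description}
The pairwise distances determine the $O(n^2)$ scales that are relevant or have clusters. The sets $P_i$
and $N_i$ and the clusters are computed greedily from their definitions.

A diagram has infinitely many sites, and we generate only those with power at most $T:=10\ln n+2$ at some
point of $P$. To do so, we go through the points $p\in P$ in turn. We use Lemma~\ref{lemma:local} with
$r=p$ to generate the sites of power at most $T$ at $p$, and we discard those that have power at most $T$
at an earlier point.

For each cluster $Q$ at scale $i$, we then list $X_i(\conv Q)$ by depth-first search. Whether given sites
all win at a common point of $\conv Q$ is a linear program. We process the diagrams one after another. In
each diagram we choose a non-empty set of sites, adding one site at a time in a fixed order and keeping the
program feasible. A cell is included at scale $i$ if it is not a projection of an initial vertex or of a
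cell listed at an earlier scale.

\begin{theorem}
\label{theorem:main}
There is an absolute constant $C$ with the following property. For every $c\ge2^{14}$, every $d$ and every
set of $n$ points in $\R^d$, the Rips filtration has a $c$-approximation of size
\[
O\big(n^{1+C/c^4}\log c\big),
\]
where the implied constant is absolute. A randomized algorithm computes such an approximation and its
barcode in time polynomial in $n$ and $d$, with success probability at least $1/2$. The approximation can
also be chosen to be a simplicial filtration.
\end{theorem}

\begin{proof}
Take $s=c^2/2^{26}$. By Theorem~\ref{theorem:ratio}, the tower is a $c$-approximation except with probability
$1/4$. The proof of Theorem~\ref{theorem:size} bounds the expected total weight of all the lists
$X_i(\conv Q)$ by~\eqref{equation:total}. By Markov's inequality, this total is at most eight times that
bound, except with probability $1/8$.

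We check that the missing sites are harmless. A diagram of scale $j$ is only evaluated on $U_j$.
Inequality~\eqref{equation:upper} also holds for a single diagram in place of $M$, with the same proof. Take
$t=10\ln n$ and a union bound over the at most $2n^2M\le2n^3$ diagrams. Except with probability
$2n^{-5}\le1/16$, in every diagram the winners at points of $U_j$ have power at most $1+t$. Suppose that $u$
wins at $x=\sum_q\theta_qq$, a convex combination of the points of some $Q\in\cl_j$. Then
\[
\sum_q\theta_qf_u(q)=f_u(x)+\frac1{2w_j^2}\sum_q\theta_q|q-x|^2\le t+2=T,
\]
so $u$ has been generated. The expected number of sites generated per diagram is at most $ne^T=n^{O(1)}$. Hence
their total number is polynomial, except with probability $1/16$. The four failure probabilities sum to $1/2$.

The depth-first search has no dead ends: a feasible partial choice extends to a cell by taking winners at a
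feasible point in the remaining diagrams. So each listed cell costs polynomially many linear programs. The tower
changes at $O(n^2)$ scales and has polynomial size, so its barcode is found by linear algebra in polynomial time.

For the last claim, we realize the barcode directly. Start with a base vertex. For each bar $[a,b)$ in degree $j$,
attach to the base vertex the boundary of a new $(j+1)$-simplex at scale $a$, and fill it at scale $b$. This
filtration has the same persistent homology as the tower, and it uses fewer than $2^{j+2}$ simplices per bar. By
Lemma~\ref{lemma:bars}, its size is at most one plus four times the weight of the tower.
\end{proof}

For $c=\Theta(\log^{1/4}n)$, the bound in Theorem~\ref{theorem:main} is $O(n\log\log n)$.

\section{Lower bound}
\label{section:lower}

A $c$-approximation has at least as many bars as the rank of any map $H_j(\ri_\alpha)\to H_j(\ri_{c^2\alpha})$,
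because this map factors through the approximation (see also~\cite[Lemma~3.1]{mccabe}). The standard source of
large rank is the join of $k$ sets of $m$ points, whose homology has dimension
$(m-1)^k$~\cite{adamaszek,mccabe}. If only its vertices are used as data, its classes are short-lived. If it is
sampled densely, the classes live long, but the sample has more than $m^k$ points. We sample it densely except that
every sample point omits one of the $k$ factors. This saves a factor $m$ and costs only an error of order $k^{-1/2}$.

The argument works in every $\ell_p$ with $1\le p\le2$, and we give it in that generality.

\begin{theorem}
\label{theorem:lower}
Let $1\le p\le2$, $c\ge1$ and $k:=\lceil(24c^2)^p\rceil$. For every $n$ there is a set of $n$ points in $\ell_p$ such
that every $c$-approximation of its Rips filtration has at least
\[
\big\lfloor\, n^{1+1/(k-1)}\,(3k)^{-2k-2}\,\big\rfloor
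\]
bars in degree $k-1$. In particular, for fixed $c$, Euclidean point sets require size
$\Omega\big(n^{1+1/(576c^4)}\big)$.
\end{theorem}

\begin{proof}
Let $m\ge2$, and split the coordinates of $\R^{km}$ into $k$ blocks of length $m$, writing $x=(x_{i,a})$. Let $J$ be the
set of non-negative vectors with $\|x\|_p=1$ that have at most one non-zero entry in each block. By radial projection,
$J$ is homeomorphic to the join of $k$ sets of $m$ points. Hence $\dim H_{k-1}(J)=(m-1)^k$.

\textbf{The point set.} For $x\in J$, set a block of smallest norm to zero and round the other entries down to multiples
of $1/k^2$. Call the result $\hat x$. The smallest block has norm at most $k^{-1/p}$, so
\[
\|x-\hat x\|_p\le k^{-1/p}+k^{1/p-2}\le2k^{-1/p}=:\delta .
\]
The choice of $k$ gives $3\delta c^2\le1/4$. Let $P:=\{\hat x\mid x\in J\}$. A point of $P$ is described by its zero block
and by a position and a value in each other block. Thus $|P|\le k\big((k^2+1)m\big)^{k-1}$.

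\textbf{A retraction.} Let $W$ be the set of points at distance less than $1/2$ from $J$. Define a continuous map
$F:\R^{km}\to\R^{km}$ by
\[
F(y)_{i,a}:=\max\Big(0,\ y_{i,a}-\max_{b\ne a}|y_{i,b}|\Big).
\]
It fixes $J$, and $F(y)$ has at most one non-zero entry in each block. Suppose that $F(y)=0$ and $x\in J$. If $x_{i,a}>0$,
then $y_{i,a}\le|y_{i,b}|$ for some $b\ne a$, and so
\[
x_{i,a}\le|x_{i,a}-y_{i,a}|+|x_{i,b}-y_{i,b}|.
\]
Each block of $x$ therefore has at most twice the norm of the same block of $x-y$, and $\|x-y\|_p\ge1/2$. So $F$ has no zero
on $W$, and $F/\|F\|_p$ retracts $W$ onto $J$.

\textbf{The rank.} Triangulate $J$ with simplices of diameter at most $\delta$. On the vertices of this triangulation,
$x\mapsto\hat x$ defines a simplicial map to $\ri_{3\delta}$. Next, map $\ri_{3\delta c^2}$ to $\R^{km}$ by the identity on
vertices, extended linearly. The image lies within distance $1/4+\delta<1/2$ of $J$, hence in $W$. The composition
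\[
J\longrightarrow\ri_{3\delta}\longrightarrow\ri_{3\delta c^2}\longrightarrow W
\]
moves each point by at most $2\delta<1/2$. It is therefore homotopic in $W$ to the inclusion, along straight lines. Since $J$
is a retract of $W$, the composition is injective on homology. Thus $H_{k-1}(\ri_{3\delta})\to H_{k-1}(\ri_{3\delta c^2})$ has
rank at least $(m-1)^k$.

Given $n$, put $y:=(n/k)^{1/(k-1)}/(k^2+1)$ and $m:=\lfloor y\rfloor$. Since $4(k^2+1)\le9k^2$, we have
\[
(y/4)^k\ge n^{k/(k-1)}\,k^{-2}\,(9k^2)^{-k}\ge n^{1+1/(k-1)}(3k)^{-2k-2}.
\]
If $m<2$, the left-hand side is less than $1$ and there is nothing to prove. Otherwise $m-1\ge y/4$ and $|P|\le n$. Adding
far-away points to reach exactly $n$ does not decrease the rank. The last claim follows from Lemma~\ref{lemma:bars} and
$k-1<576c^4$ for $p=2$.
\end{proof}

Together, Theorems~\ref{theorem:main} and~\ref{theorem:lower} determine the order of the optimal exponent.

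\begin{corollary}
\label{corollary:lp}
Let $1\le p\le2$, and let $c$ be a constant larger than a suitable absolute constant. The worst-case size of a smallest
$c$-approximation of the Rips filtration of $n$ points in $\ell_p$ is $n^{1+\Theta(1/c^{2p})}$. For Euclidean point sets it is
$n^{1+\Theta(1/c^4)}$.
\end{corollary}

\begin{proof}
The lower bound is Theorem~\ref{theorem:lower}. For the upper bound, we use Schoenberg's theorem~\cite{schoenberg} that the
metric $\|x-y\|_p^{p/2}$ embeds isometrically into Hilbert space. The $\ell_p$-Rips complex at scale $\alpha$ is then the
Euclidean Rips complex of the embedded points at scale $\alpha^{p/2}$. A $c^{p/2}$-approximation of the latter filtration is a
$c$-approximation of the former after relabeling the scales, and Theorem~\ref{theorem:main} provides one.
\end{proof}

\section{Conclusion}
\label{section:conclusion}

For Euclidean data, the dimension is no obstacle to sparse Rips filtrations once a constant factor is tolerated. The whole
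barcode has a $c$-approximation of size $n^{1+O(1/c^4)}$, and this is optimal up to the constant in the exponent. The same holds
for \v{C}ech filtrations, which are interleaved with Rips filtrations by a constant factor.

Several questions remain. Our algorithm runs in polynomial time, but with a large exponent, and it would be valuable to build the
tower in almost linear time. For size $n\,\mathrm{polylog}\,n$, Theorem~\ref{theorem:main} achieves the factor $O(\log^{1/4}n)$,
while Theorem~\ref{theorem:lower} only shows that a factor $\Omega((\log n/\log\log n)^{1/8})$ is necessary. The lower bound uses
homology in degree $\Theta(c^4)$, so smaller approximations may exist when the degree is fixed and $c$ is large. Finally, our upper
bound relies on the Euclidean structure and does not extend to the $L_\infty$-norm or to arbitrary metric spaces.

\end{document}
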